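\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title{Average degrees of edge-chromatic critical graphs\\ without large bicliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{cla}{Claim}[section]

\newcommand{\D}{\Delta}
\newcommand{\avd}{\overline{d}}
\newcommand{\phiv}{\varphi}
\newcommand{\phibar}{\bar{\varphi}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an edge-$\D$-critical graph of order $n$ and average degree $\avd$. Vizing conjectured in 1968 that $\avd\ge \D-1+\frac3n$. We prove that, for every bipartite graph $F$ and every $\eta>0$,
$$\avd\ge \D-\eta$$
whenever $G$ contains no copy of $F$ and its minimum degree exceeds a constant depending only on $F$ and $\eta$. So Vizing's conjecture holds for these graphs, however large $n$ is compared with $\D$. The result follows from a bound for all edge-$\D$-critical graphs, namely $\avd\ge\D-\eta-An_0/n$. Here $A$ is an absolute constant and $n_0$ counts the vertices that are close to a vertex of small degree or to a large biclique. The main new tool is a recoloring lemma that produces repeated missing colors where the pigeonhole principle gives none.
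\end{abstract}

{\small {\it Keywords:} edge-coloring; edge-critical graphs; average degree; Kempe chains}

\section{Introduction}

Graphs in this paper are finite and simple. We write $\D$, $\avd(G)$ and $\chi'(G)$ for the maximum degree, the average degree and the chromatic index of a graph $G$. By Vizing's theorem, $\chi'(G)$ is $\D$ or $\D+1$. If $\chi'(G)=\D+1$ while every proper subgraph of $G$ can be edge-colored with $\D$ colors, then $G$ is {\it edge-$\D$-critical}. Such graphs are expected to be almost regular.

\begin{conj}[Vizing \cite{viz68}]\label{conj}
Every edge-$\D$-critical graph $G$ of order $n$ satisfies $\avd(G)\ge\D-1+\frac3n$.
\end{conj}

The conjecture is known for $\D\le6$; see \cite{lmz,sstf}. For general $\D$, bounds of the form $(\frac12+o(1))\D$ were given by Fiorini \cite{fio}, Haile \cite{hai}, and Sanders and Zhao \cite{sz}. Woodall \cite{woo} reached $\frac23(\D+2)$ for $\D\ge15$. Cao, Chen, Jiang, Liu and Lu \cite{ccjll} improved this for $\D\ge 56$, proving in particular that
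$$\avd(G)\ge0.69241\D-0.15658\qquad\text{for }\D\ge66.$$
Cao and Chen then obtained $\frac34\D-8$ in \cite{cc1}, and in \cite{cc2} they showed that
$$\avd(G)\ge(1-o(1))\D.$$
Further lower bounds appear in the recent preprint \cite{two}, whose full text was not available to us. Chen, Ma, Su and Wang \cite{cmsw} solved the corresponding problem for multigraphs. The conjectured bound itself has been proved for large dense graphs: by Shan \cite{shan} when $\D\ge\frac{13}{14}n$, and by Chen, Folz and Shan \cite{cfs} when $\D\ge n/(5-c)$ for a fixed $0<c<1$.

The usual adjacency lemmas rest on the pigeonhole principle. If the vertices near a critical edge miss more than $\D$ colors in total, then two of them miss the same color, and this starts a recoloring. When $\avd(G)$ exceeds $\D-1$, an average neighborhood misses fewer than $\D$ colors in total, and this argument is no longer available. We show that repeated missing colors can still be produced away from large bicliques, and we obtain the following bound.

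\begin{thm}\label{main}
There is an absolute constant $A$ such that, for every integer $s\ge2$ and every $\eta>0$, the following holds for some $\eps>0$. Let $G$ be an edge-$\D$-critical graph of order $n$. Call a vertex {\em exceptional} if its degree is less than $1/\eps$, or if it lies in a set of $s$ vertices with more than $\eps\D$ common neighbors. Let $n_0$ be the number of vertices at distance at most $3$ from some exceptional vertex. Then
$$\avd(G)\ge\D-\eta-A\,\frac{n_0}{n}.$$
\end{thm}

Letting $\eta\to0$ gives $\avd(G)\ge\D-A$ for every edge-$\D$-critical graph. This improves the bounds of \cite{ccjll,cc1,cc2} for large $\D$, although our constant $A$ is very large. The main content of the theorem is the case in which $n_0/n$ is small. A graph with no $K_{s,t}$ and with minimum degree at least $t/\eps$ has no exceptional vertex, so we get the following.

\begin{cor}\label{cor}
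For every bipartite graph $F$ and every $\eta>0$ there is $\delta_0$ such that every edge-$\D$-critical graph $G$ with minimum degree at least $\delta_0$ and no subgraph isomorphic to $F$ satisfies $\avd(G)\ge\D-\eta$. In particular, taking $\eta=\frac12$, Conjecture~\ref{conj} holds for these graphs.
\end{cor}

The condition on $F$ cannot be dropped. For even $\D$, the graph obtained from $K_{\D+1}$ by deleting a matching of size $\D/2-1$ is edge-$\D$-critical \cite{pla}, and its average degree is $\D-1+\frac3n$. We do not settle Conjecture~\ref{conj} in general. Theorem~\ref{main} shows that in any counterexample a positive proportion of the vertices is close to a large biclique or to a vertex of bounded degree.

Two of our ingredients have precedents. Treating an edge to a vertex of small degree as a missing color goes back to Woodall \cite{woo} and is also used in \cite{ccjll,cmsw}. Lemmas~\ref{fork} and~\ref{repair} are related to the fork and kite lemmas of \cite{ccs,ccjs}. The only result on edge-coloring that the proof quotes is Vizing's Adjacency Lemma.

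Section 2 contains the recoloring lemmas, and Section 3 derives Theorem~\ref{main} from them by discharging. We use the following notation. The {\it deficiency} of a vertex $v$ of $G$ is $k(v)=\D-d(v)$, and $k(X)=\sum_{v\in X}k(v)$. A {\it coloring} is a proper edge-coloring from a palette of at most $\D$ colors; the palette is $\{1,\dots,\D\}$ unless another is named. The set of colors missing at $v$ under $\phiv$ is $\phibar(v)$.

An {\it $(a,b)$-chain} is a component of the spanning subgraph formed by the edges colored $a$ or $b$, and $P_v(a,b)$ is the chain containing $v$. To {\it switch} a chain is to exchange its two colors. If $v$ misses $a$, then to {\it trade $a$ for $b$ at $v$} is to switch $P_v(a,b)$, after which $v$ misses $b$. Nothing changes if $v$ already misses $b$. When we trade at several vertices simultaneously, each chain involved is switched once.

For a colored graph $H$ and a set $C$ of colors, $H_C$ is the spanning subgraph formed by the edges with colors in $C$. A {\it $C$-recoloring} replaces the coloring of $H_C$ by any coloring of $H_C$ with palette $C$. It preserves the number of colors of $C$ missing at each vertex. Recolorings on disjoint sets of colors can be performed independently of each other.

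\section{Lemmas}

\begin{lem}[Vizing's Adjacency Lemma \cite{viz65}]\label{VAL}
If $xv$ is an edge of an edge-$\D$-critical graph, then $v$ has at least $\D-d(x)+1$ neighbors of degree $\D$ other than $x$.
\end{lem}

The hypothesis on common neighbors is used only through the next lemma, which is the counting argument of K\H{o}v\'ari, S\'os and Tur\'an \cite{kst}.

\begin{lem}\label{sparse}
Let $0<\xi<1$, and let $X,Y$ be vertex sets with $|X|\ge4s/\xi^2$ and $|Y|\le\D/\xi$. If any $s$ vertices of $X$ have at most $(\xi^2/4)^{s+1}\D$ common neighbors, then $\sum_{x\in X}|N(x)\cap Y|\le\xi\D|X|$.
\end{lem}

\begin{proof}
The vertices of $Y$ with at most $\xi^2|X|/2$ neighbors in $X$ contribute at most $\xi\D|X|/2$. Every other vertex of $Y$ is a common neighbor of at least a $(\xi^2/4)^s$ proportion of the $s$-subsets of $X$. So there are at most $\xi^2\D/4$ such vertices, and each contributes at most $|X|$.
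\end{proof}

Let $H$ be a graph that has a coloring with palette $J$. Call $T\subseteq V(H)$ {\it balanced} if, in every such coloring, all colors of $J$ are missing at the same number of vertices of $T$. That number is determined by the degrees, so it does not depend on the coloring. Hence a chain that is a path of positive length cannot have exactly one end in $T$.

\begin{lem}\label{fork}
Let $T$ be balanced, let $w\in T$ and $u\in N(w)$, and let $v_1,v_2\notin T$ be distinct neighbors of $u$. Then there are no coloring $\phiv$ and colors $\beta\in\phibar(w)$, $t_1\in\phibar(v_1)$, $t_2\in\phibar(v_2)$ such that $t_2\notin\{t_1,\beta,\phiv(wu)\}$.
\end{lem}

\begin{proof}
Suppose otherwise, and let $a=\phiv(wu)$. At $v_1$, trade $t_1$ for $\beta$ and then $\beta$ for $a$. At $v_2$, trade $t_2$ for $\beta$. These chains avoid $w$, since $w$ could only be an end of them. Now $v_1$ misses $a$ and $v_2$ misses $\beta$. Let $b$ and $c$ be the colors of $uv_1$ and $uv_2$.

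We have $b\ne\beta$, since otherwise $wuv_1$ is an $(a,\beta)$-chain with exactly one end in $T$. The edge $uv_1$ lies on $P=P_w(\beta,b)$, since otherwise switching its chain gives the same contradiction.

Suppose that $P$, starting from $w$, meets $v_1$ before $u$. Exchange $\beta$ and $b$ on the part of $P$ from $w$ to $v_1$, and recolor $uv_1$ with $a$ and $wu$ with $b$. This is a coloring in which $\beta$ is missing at fewer vertices of $T$, a contradiction.

So $P$ meets $u$ first. Exchange $\beta$ and $b$ on the part of $P$ from $w$ to $u$, uncolor $wu$, recolor $uv_1$ with $a$, and recolor $uv_2$ with $\beta$. Now $w$ misses $a$ and $b$, the vertex $v_1$ misses $b$, and $u$ misses $c$ but not $b$. Switch $Q=P_u(b,c)$. If $w\notin V(Q)$, color $wu$ with $b$. Otherwise the ends of $Q$ are $u$ and $w$, so $v_1$ still misses $b$, and we recolor $uv_1$ with $b$ and color $wu$ with $a$. In both cases $\beta$ is again missing at fewer vertices of $T$.
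\end{proof}

A {\it condition of color $c$} is a statement, true in the current coloring, that a given edge has color $c$ or that a given vertex misses $c$. There is at most one $(a,b)$-chain whose switch destroys it, and there is none if $c\notin\{a,b\}$. A set of conditions is {\it $m$-bounded} if it has at most $m$ conditions of each color.

\begin{lem}\label{three}
Let $a\ne a'$ be colors and let $\Pi$ be an $m$-bounded set of conditions, where $m\ge1$. Suppose that at least $140m$ distinct vertices $x_i$ miss a color $t$, and that each $x_i$ is incident with an edge $e_i$ of color $c$. For each $i$, let $\Pi_i$ be a set of at most three conditions whose colors are not in $\{a,a',c\}$, and which are not destroyed by trading $t$ for $a$, or $t$ for $a'$, at $x_i$. Then, for some $i$, there is a coloring satisfying $\Pi\cup\Pi_i$ in which $e_i$ has color $a$ and $x_i$ misses $a'$.
\end{lem}

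\begin{proof}
Call a chain {\it blocked} if its switch destroys a condition of $\Pi$. For each pair of colors, the blocked chains have at most $4m$ ends.

Let $a^*=a$ if $c\ne a$, and $a^*=a'$ if $c=a$. Unless $t=a^*$, switch each unblocked $(t,a^*)$-chain independently with probability $\frac12$. For all but $4m$ indices $i$, with probability at least $\frac1{16}$ the vertex $x_i$ now misses $a^*$ and $\Pi_i$ still holds. Fix an outcome with more than $8m$ such indices. If $c=a$, we are done.

Otherwise, trade $a$ for $c$ at those of these $x_i$ whose chains are unblocked. Their edges $e_i$ receive color $a$. Then trade $c$ for $a'$ at those of the remaining $x_i$ whose chains are unblocked. Each of these two steps loses at most $4m$ indices and affects no $\Pi_i$.
\end{proof}

The following lemma replaces the pigeonhole principle. The important point is that $\alpha$ and $\alpha'$ may be arbitrarily small. We postpone its proof to Section~\ref{secboost}.

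\begin{lem}\label{boost}
For all $s\ge2$ and $\alpha,\alpha'\in(0,1)$, the following holds if $\gamma>0$ is small enough and $\D\ge1/\gamma$. Let $H$ have a coloring with palette $C$, and write $k_H(X)=\sum_{v\in X}(|C|-d_H(v))$. Let $Z$ be a set of vertices, each missing at most $\gamma\D$ colors, any $s$ of which have at most $\gamma\D$ common neighbors. Call a vertex $u$ {\em rich} if $k_H(N_H(u)\cap Z)\ge\alpha'\D$. Suppose that $T\subseteq Z$, that $k_H(T)\ge\alpha\D$, and that every vertex of $T$ has at most $10^{-6}\alpha\D$ neighbors in $H$ that are not rich. Then $H$ has a coloring with palette $C$ in which some color is missing at $140$ or more vertices of $T$.
\end{lem}

From now on $G$ is edge-$\D$-critical and $z$ is a vertex of $G$. The definitions below refer to $z$ and to a coloring $\phiv$ of a spanning subgraph $H$ of $G$. Our plan is to uncolor some edges at $z$, use the colors released in this way, and then repair these edges with colors that were kept aside.

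A neighbor $v$ of $z$ in $G$ is {\it reparable within} a color set $C$ if the following holds. Whenever $\psi$ is a coloring of a spanning subgraph $H'$ of $G-zv$ in which each color of $C$ has the same class as in $\phiv$, and $\beta\in\bar\psi(v)\setminus C$, the graph $H'+zv$ has a coloring in which each color outside $C\cup\{\beta\}$ has the same class as in $\psi$.

A {\it spider at $u$} consists of eight paths $uv_ix_i$ with distinct ends $x_i$, whose $16$ edges have distinct colors, together with a set $S$ of $34$ further colors missing at every $x_i$. All these $50$ colors are required to be missing at $z$.

\begin{lem}\label{repair}
A neighbor $v$ of $z$ is reparable within $C$ if, after some $C$-recoloring, there is a color $p\in C$ missing at $z$ for which one of the following holds.
\begin{itemize}
\item[(a)] The vertex $v$ misses $p$.
\item[(b)] An edge $vx$ has color $p$, and some color of $C$ is missing at both $x$ and $z$.
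\item[(c)] An edge $vu$ has color $p$, and there is a spider at $u$ whose colors lie in $C\setminus\{p\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $H',\psi,\beta$ be as in the definition, and apply the recoloring to $\psi$. Let $J=(C\cap\bar\psi(z))\cup\{\beta\}$. We work in $H'_J$ with palette $J$. If some coloring has a color missing at both $z$ and $v$, we are done. Otherwise (a) fails, and $T=\{z,v\}$ is balanced, because these two vertices together miss at least $|J|$ colors. The vertices $x$, $x_i$ and $v_i$ in (b) and (c) then lie outside $T$. A trade at $x$ or $x_i$ that involves $\beta$ therefore does not affect $v$.

In case (b), make $x$ miss $\beta$ by a trade. Then the edge $vx$ is a $(p,\beta)$-chain with exactly one end in $T$, a contradiction.

Consider case (c). A color of $S$ is {\it new} if it has not been involved in a trade so far.

{\it Step 1: we make each $x_i$ miss the color of $uv_i$.} Let $q$ and $c$ be the colors of $uv_i$ and $v_ix_i$. At $x_i$, trade a new color for $\beta$ and $\beta$ for $p$, and then another new color for $\beta$ and $\beta$ for $q$. If $uv_i$ still has color $q$, we are done with $i$. Otherwise it has color $\beta$, and so it lies on $P_v(p,\beta)$. Trading $p$ for $\beta$ at $x_i$ therefore leaves it unchanged. Now trade $\beta$ for $c$ and then $q$ for $\beta$ at $x_i$. The edges $uv_i$ and $v_ix_i$ end with colors $c$ and $q$, and $x_i$ misses $c$. These trades do not involve the colors of the other seven paths.

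{\it Step 2: we separate two of the paths.} Take each of the $16$ edges $e$ in turn. Let it lie on the $i$th path and have color $t$, and choose a new color $\sigma$. Trade $\sigma$ for $t$ at all $x_j$ with $j\ne i$, except those whose chain contains $e$. At most two $x_j$ are excepted if $e=uv_i$. At most one is excepted if $e=v_ix_i$, because $x_i$ is then an end of that chain. So there are at most $24<\binom82$ exceptions in all. We may thus assume that $x_1$ and $x_2$ each miss all four colors of the first two paths, apart from the color of their own edge.

At $x_1$ and $x_2$ simultaneously, trade a new color for $\beta$, then $\beta$ for $p$, and then the last new color for $\beta$. Let $J'$ consist of $\beta$, $p$ and the four colors of the two paths. In $H'_{J'}$ the vertices $x_1,x_2$ have degree one. Hence every coloring of $H'_{J'}-v_1x_1-v_2x_2$ with palette $J'$ extends to $H'_{J'}$, and $T$ is balanced in this smaller graph too. There $v_1$ and $v_2$ miss the colors of the deleted edges, contrary to Lemma~\ref{fork}.
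\end{proof}

We fix the absolute constants
$$L=500,\qquad R=10^6,\qquad K=2^{3R},\qquad k_0=200K.$$

\begin{lem}\label{close}
Let $S$ be a set of at most $34$ colors, all missing at each vertex of a set $X$. There is a set of {\em stuck} vertices, missing at most $2|S||X|\D$ colors in total, with the following property. Let $x\notin X$ be a vertex that is not stuck and misses at least $10R$ colors, and let $B$ be a set of at most $2R$ colors disjoint from $S$. Then a recoloring on $S$ and at most $|S|$ other colors outside $B$ makes $S$ missing at every vertex of $X\cup\{x\}$.
\end{lem}

\begin{proof}
Call $x\notin X$ stuck if, for some $\sigma\in S$, more than half of the colors missing at $x$ are colors $t\ne\sigma$ for which $P_x(\sigma,t)$ meets $X$. Such a chain has $x$ and a vertex of $X$ as its ends. So each pair $(\sigma,t)$ is counted for at most $|X|$ vertices $x$, which gives the bound.

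If $x$ is not stuck, choose distinct missing colors $t_\sigma\notin S\cup B$ of $x$, one for each $\sigma\in S$, such that $P_x(\sigma,t_\sigma)$ avoids $X$. Trade each $t_\sigma$ for $\sigma$ at $x$.
\end{proof}

Let $P$ be a path of $H$ of length $1$ or $2$. Call $P$ {\it flexible} if, for every set $B$ of at most $2R$ colors not used on $P$, there is a set $C$ of at most $20$ colors, disjoint from $B$ and containing the colors of $P$, such that after some $C$-recoloring all colors on $P$ are missing at $z$. A path whose colors are already missing at $z$ is flexible.

\begin{lem}\label{flex}
Suppose that $k(z)\ge k_0$. Consider the directed paths with a given sequence of one or two colors that are not flexible and whose last vertex $x\ne z$ has $k(x)\ge k_0$. The sum of $k(x)$ over these paths is at most $K\D/4$.
\end{lem}

\begin{proof}
Suppose not. Let the color sequence be $(c)$ or $(q,c)$. The paths have distinct last vertices. For each path $P$, fix a set $B(P)$ witnessing that it is not flexible.

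Form a set $C'$ by taking each color outside the sequence independently with probability $\frac12$. Say that $P$ {\it survives} if $C'\cap B(P)=\emptyset$, its last vertex $x$ misses at least $k(x)/4$ colors of $C'$, and $z$ misses at least three colors of $C'$. This has probability at least $2^{-2R-1}$. So for some $C'$, the last vertices of the surviving paths miss more than $34\D$ colors of $C'$ in total. Take three colors $a,a',a''\in C'$ missing at $z$. Five applications of Lemma~\ref{close} in $H_{C'}$, starting with $X=\{z\}$, make these colors missing at $z$ and at the last vertices of five surviving paths.

We now make at most four simultaneous trades at these five vertices. Each trade involves a color missing at $z$, so at most one of the vertices lies on the chain of $z$. We discard that vertex and leave that chain unswitched. For paths of length $1$, it suffices to trade $a'$ for $c$. For paths of length $2$, trade $a$ for $q$ and then $a'$ for $c$. Each remaining path now has colors $(a,a')$ or $(q,a')$, and its last vertex misses $q$. If all of them have colors $(q,a')$, trade $q$ for $a'$ and then $a''$ for $q$, which gives them colors $(a',a'')$.

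Thus all colors on some surviving path $P$ become missing at $z$. We used at most $3+15+2=20$ colors, none of them in $B(P)$, a contradiction.
\end{proof}

Now let $y\in N(z)$ and let $\phiv$ be a coloring of $G-zy$. A neighbor $v$ of $z$ is {\it robust} if, for every set $B$ of fewer than $R$ colors, $v$ is reparable within a set of at most $L$ colors disjoint from $B$. A set $F\subseteq N(z)\setminus\{y\}$ is {\it removable} if, for every set $B$ of at most $L$ colors, any $L$ or fewer vertices of $F$ are reparable within pairwise disjoint sets that avoid $B$. Since $L+L^2<R$, the robust vertices other than $y$ form a removable set.

\begin{lem}\label{robust}
Suppose that $k(z)\ge k_0$. Let $D(v)$ be the sum of $k(x)$ over the neighbors $x\ne z$ of $v$ with $k(x)\ge k_0$. Then the sum of $D(v)$ over the non-robust neighbors $v$ of $z$ with $D(v)\ge K\D$ is at most $Kd(z)\D$.
\end{lem}

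\begin{proof}
Suppose that flexible edges $vx$ contribute more than $(R+2)\D$ to $D(v)$. Given a set $B$ of fewer than $R$ colors, choose $\sigma\in\phibar(z)\setminus B$. One of these edges $vx$ has its color outside $B\cup\{\sigma\}$ and has $x$ not stuck for $S=\{\sigma\}$ and $X=\{z\}$. Make $x$ miss $\sigma$ by Lemma~\ref{close}, avoiding $B$ and $\phiv(vx)$. Then use the flexibility of $vx$, avoiding $B$ and the colors just used. By Lemma~\ref{repair}(b), $v$ is robust.

So for each $v$ in the sum, at least half of $D(v)$ comes from edges that are not flexible. Such edges have one of the colors present at $z$, and Lemma~\ref{flex} gives the bound.
\end{proof}

Next we look for spiders. A {\it path system} consists of a nonempty set $Z^*$ of vertices of deficiency at least $k_0$, a nonempty set $N_x\subseteq N(x)$ for each $x\in Z^*$, and a family of directed paths $uvx$ of $G$ with $x\in Z^*$ and $v\in N_x$. The path $uvx$ has {\it weight} $k(x)/(|N_x|\D)$. The {\it load} $\ell(u)$ is the total weight of the paths starting at $u$. Put
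$$\tau=\min_{x\in Z^*}|N_x|\qquad\text{and}\qquad k_*=\min_{x\in Z^*}k(x).$$
The system is {\it $\kappa$-even} if $\kappa\ge1/\tau$, the paths with given $u$ and $v$ have total weight at most $\kappa$, and the paths with given $u$ and $x$ have total weight at most $\kappa k(x)/\D$.

A vertex $u$ is {\it receptive} in $H$ if, for every set $B$ of at most $R$ colors, there is a set $C$ of at most $L-2$ colors, disjoint from $B$, such that some $C$-recoloring of $H$ has a spider at $u$ with colors in $C$.

\begin{lem}\label{recept}
Take a $\kappa$-even path system, $z\in Z^*$, $y\in N(z)$ and $\lambda\ge200K\kappa$. Let $\phiv$ be a uniformly random coloring of $G-zy$. There is a vertex set $W=W(\phiv)$ with the following properties.
\begin{itemize}
\item[(i)] Each vertex lies in $W$ with probability at most $K(1/k_*+\kappa/\lambda)\le\frac1{100}$.
\item[(ii)] Let $H$ be obtained from $G-zy$ by deleting any set of edges at $z$. Then at most $Kd_H(z)\D/(\lambda\tau)$ vertices $u\notin W\cup\{z\}$ with $\ell(u)\ge\lambda$ fail to be receptive in $H$.
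\end{itemize}
\end{lem}

\begin{proof}
Let $u\ne z$ have load $\ell\ge\lambda$, and let $\mathcal P$ be the set of paths of the system that start at $u$ and avoid $z$. Let $\omega_c$ be the weight of the paths in $\mathcal P$ whose last edge has color $c$. Put $u$ in $W$ if $\omega_c>\ell/(100R)$ for some $c$.

(i) Fix an edge $e'$ of $G-zy$. Let $P\in\mathcal P$ have last edge $e$ and last vertex $x$. When $\phiv(e)=\phiv(e')$, let $b_P$ be the number of $t\in\phibar(x)$ for which $P_x(\phiv(e),t)$ contains $e'$; otherwise let $b_P=0$. For each of the other colors $t\in\phibar(x)$, switching that chain gives a coloring from which both $\phiv$ and $t$ can be recovered. Hence
$$k(x)\Pr[\phiv(e)=\phiv(e')]\le1+\mathbb E\,b_P.$$
For each $t$, the chain through $e'$ has at most two ends, and an end $x$ determines $P$. So $\sum_Pb_P\le2\D$, and therefore $\mathbb E\,\omega_{\phiv(e')}\le\ell/k_*+2/\tau$. Summing with weights over the last edges $e'$ of the paths in $\mathcal P$ gives $\mathbb E\sum_c\omega_c^2\le\ell(\ell/k_*+2\kappa)$. Markov's inequality now gives (i).

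(ii) At most $2d_H(z)\D$ color sequences contain a color present at $z$. By Lemma~\ref{flex}, the paths of the system that avoid $z$ and are not flexible in $H$ have total weight at most $Kd_H(z)\D/(2\tau)$. So it suffices to show that $u\notin W$ is receptive when such paths have weight at most $\ell/2$ in $\mathcal P$.

Given $B$, choose a set $S$ of $34$ colors outside $B$ that are missing at $z$. We select eight paths in turn. For each, we first use Lemma~\ref{close}, avoiding the colors of the path, to make $S$ missing at its last vertex. Here $X$ consists of $z$ and the earlier last vertices. We then use flexibility to make the colors of the path missing at $z$. Apart from $S$, each recoloring uses only colors that are outside $B$ and have not been used before. In total we use at most $34+8(34+20)\le L-2$ colors, and we obtain a spider.

At each step we need a flexible path in $\mathcal P$ whose colors are outside $B$ and unused, and whose last vertex is neither stuck nor in $X$. The paths through $z$ weigh at most $2\kappa$. Those with an excluded color weigh at most $2R\kappa+\ell/50$. Those with an excluded last vertex weigh at most $(2\cdot34\cdot8+8)\kappa$. These amounts add up to less than $\ell/2$, so a suitable path exists.
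\end{proof}

\begin{lem}\label{final}
In the setting of Lemma~\ref{recept}, suppose that at most $\D/16$ vertices of $N(y)\setminus\{z\}$ have load less than $\lambda$. Then, with probability at least $0.9$, there is no removable set $F$ with
$$d(z)-1-|F|\le\min\Big\{\frac\D4,\ \frac{\lambda\tau}{4K}\Big\}.$$
\end{lem}

\begin{proof}
With probability at least $0.9$ we have $|W\cap N(y)|\le\D/10$. Assume this, suppose that $F$ exists, and let $H=G-zy-\{zv:v\in F\}$. At most $\D/16+\D/10+\D/4$ neighbors of $y$ in $H$ are not receptive, while $z$ misses at least $3\D/4$ colors in $H$. So some color $p$ missing at $z$ is either missing at $y$ or appears on an edge from $y$ to a receptive vertex. In the first case, color $zy$ with $p$. In the second, choose $\beta\in\phibar(y)$, take a spider that avoids $p$ and $\beta$, and apply Lemma~\ref{repair}(c). In both cases $H+zy$ has a coloring that agrees with $\phiv$ outside a set $B$ of at most $L$ colors.

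Restore each deleted edge whose color is outside $B$, with its original color. At most $L$ edges $zv$ remain, and their ends $v$ are reparable within pairwise disjoint sets $C_v$ that avoid $B$. We repair them one at a time. When we reach $v$, let $B'$ be the union of $B$ and the sets already used. The classes of the colors outside $B'$ are those of $\phiv$. Since $\phiv(zv)\in B$ and $v\neq y$, the vertex $v$ misses a color of $B'$. So $zv$ can be added by changing only colors in $B'\cup C_v$. In the end $G$ is colored with $\D$ colors, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{boost}}\label{secboost}

Let $n_c$ be the number of vertices of $T$ missing $c$, and suppose that $n_c<140$ for all $c$ in every coloring. Choose a coloring that maximizes $\sum_cn_c^2$, and put $\nu=\alpha/140^2$. Since $\sum_cn_c\ge\alpha\D$, there is a set $J$ of at least $\nu\D$ colors on which $n_c$ takes the same positive value.

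Let $\Pi_0$ be the $140$-bounded set of conditions that lists all missing colors of all vertices of $T$. In any coloring satisfying $\Pi_0$, the set $T$ is balanced in $H_J$. Indeed, a $J$-recoloring preserves $\sum_{c\in J}n_c$, so making these numbers unequal would increase $\sum_cn_c^2$. We will construct such a coloring that contradicts Lemma~\ref{fork}.

\medskip\noindent{\bf Claim A.} {\it Let $\Pi$ be an $m$-bounded set of conditions with $m\ge140$, let $a\ne a'$ be colors, and let $Y$ be a set of at least $300m\D/\alpha'$ rich vertices. For each $u\in Y$, let $\Pi_u$ be a set of at most three conditions with colors outside $\{a,a'\}$. Then there are $u\in Y$, $x\in N_H(u)\setminus T$, and a coloring satisfying $\Pi\cup\Pi_u$ in which $ux$ has color $a$ and $x$ misses $a'$.}

\begin{proof}
Consider the triples $(u,x,t)$ with $u\in Y$, $x\in N_H(u)\cap Z$ and $t$ missing at $x$. Each $u$ is in at least $\alpha'\D$ of them. Discard the at most $3\gamma\D$ in which $ux$ has the color of a condition in $\Pi_u$. Discard also those in which trading $t$ for $a$ or for $a'$ at $x$ destroys a condition in $\Pi_u$. There are at most $12$ of these, because $t$ must be the color of that condition, and the chain in question has at most two ends. Finally, discard the triples with $x\in T$, of which there are at most $140\D^2$ in all.

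At least $\alpha'\D|Y|/2-140\D^2\ge140m\D^2$ triples remain. So at least $140m$ of them have the same $t$ and the same color on $ux$. Their vertices $x$ are distinct, and Lemma~\ref{three} applies.
\end{proof}

Set aside two colors $g,g'\in J$, and let $J'=J\setminus\{g,g'\}$. Let $X$ be the set of vertices of $T$ that miss a color of $J'$. Then $|X|\ge\nu/(2\gamma)$. Put $N=\lceil300\cdot140\D/\alpha'\rceil$ and $m=\lceil24N/(\nu\D)\rceil$.

While keeping $\Pi_0$, we find paths $w_iu_ix_i$ for $1\le i\le N$, one at a time. The $u_i$ will be distinct rich vertices, with $w_i\in X$ and $x_i\notin T$. Both edges of the path will have colors in $J'$, and $x_i$ will miss a color of $J'$. These three facts form a set $\Pi_i$ of conditions, which is kept from then on.

Suppose that fewer than $N$ paths have been found. Call a color of $J'$ {\it fresh} if it is the color of fewer than $m$ conditions in the sets $\Pi_i$, $i\ge1$, obtained so far. At most $\nu\D/8$ colors of $J'$ are not fresh. Choose two fresh colors $a,a'$. Every $w\in X$ is joined to at least
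$$\nu\D-4-\nu\D/8-\gamma\D-10^{-6}\alpha\D\ \ge\ \nu\D/2$$
rich vertices by edges with fresh colors other than $a,a'$. Choose $\xi<\nu/2$, depending only on $\alpha$ and $\alpha'$, such that $\D/\xi\ge N+300(m+140)\D/\alpha'$. If $\gamma$ is small enough, Lemma~\ref{sparse} shows that more than $\D/\xi$ rich vertices are reached in this way.

Let $Y$ consist of these vertices, without the earlier $u_i$. For $u\in Y$, let $\Pi_u$ specify the color of one such edge from $X$ to $u$. The conditions kept so far are $(m+140)$-bounded, because each step adds conditions of three distinct fresh colors. So Claim A gives the next path.

Once all $N$ paths have been found, apply Claim A again, with $\Pi=\Pi_0$, $Y=\{u_1,\dots,u_N\}$, $\Pi_{u_i}=\Pi_i$ and $(a,a')=(g,g')$. We obtain an index $i$ and a coloring satisfying $\Pi_0\cup\Pi_i$ in which $u_i$ is joined by an edge of color $g$ to a vertex $x\notin T$ that misses $g'$. In $H_J$, the vertices $w_i,u_i,x_i,x$ contradict Lemma~\ref{fork} with $t_2=g'$. \qed

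\section{Proof of Theorem \ref{main}}

We must show that $k(V(G))\le\eta n+An_0$. Put $\Lambda=200K$, $A=k_0+64\Lambda$ and $\rho_0=1/32$. Choose constants
$$\eta,\ \frac1s,\ \frac1{k_0}\ \gg\lambda_0\gg\rho_1\gg\lambda_1\gg\rho_2\gg\lambda_2\gg\gamma\gg\rho_3\gg\lambda_3\gg\theta\gg\xi\gg\eps,$$
each sufficiently small in terms of those before it. In particular, $\lambda_i/\rho_i\le\eta/9$ for $0\le i\le3$.

Let $Z_0$ consist of the exceptional vertices and their neighbors. Divide the other vertices of positive deficiency into
$$Z_1=\{x:k(x)<k_0\},\qquad Z_2=\{x:k_0\le k(x)\le\gamma\D\},\qquad Z_3=\{x:k(x)>\gamma\D\}.$$
If any of these three sets is nonempty, then $\D\ge1/\eps$. We show that $k(Z_0)\le An_0$ and that $k(Z_i)\le\eta n/3$ for $i=1,2,3$.

Each set is treated by a separate discharging process. A {\it test} for a vertex set $Z$ is a triple $(p,\lambda,\rho)$, where $p(x,u)\ge0$ is defined for $x\in Z$ and $u\in V(G)$. For $Z^*\subseteq Z$, the {\it $p$-load} of $u$ is $\sum_{x\in Z^*}k(x)p(x,u)$. A vertex $x\in Z^*$ {\it passes} the test if the sum of $p(x,u)$ over the vertices $u$ of $p$-load less than $\lambda$ is at most $\rho$. Given a list of tests, a {\it core} is a nonempty set $Z^*\subseteq Z$ all of whose vertices pass every test. We start with $Z^*=Z$ and apply the following rule as long as possible.

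\begin{itemize}
\item {\bf Rule of Discharge:} if $x\in Z^*$ fails a test $(p,\lambda,\rho)$, then $x$ sends $k(x)p(x,u)/\rho$ to every vertex $u$ of $p$-load less than $\lambda$, and $x$ is deleted from $Z^*$.
\end{itemize}

\begin{cla}\label{core}
Suppose that all the functions $p(x,u)$ vanish for $u$ outside a set $U$. If $Z$ has no core, then $k(Z)\le|U|\sum\lambda/\rho$, where the sum is over the tests.
\end{cla}

\begin{proof}
Every $x\in Z$ is deleted, and it sends at least $k(x)$. When $u$ first receives charge under a test, its $p$-load is less than $\lambda$, and this load includes the contributions of the present sender and all later ones. So $u$ receives at most $\lambda/\rho$ under that test.
\end{proof}

We use two kinds of functions. Let $p_1(x,u)=1/\D$ if $xu\in E(G)$, and $p_1(x,u)=0$ otherwise. Its load is $\ell_1(u)=k(N(u)\cap Z^*)/\D$. Given sets $N_x\subseteq N(x)$ and a family of paths $uvx$ with $v\in N_x$, let $p_2(x,u)$ be the number of these paths from $u$ to $x$, divided by $|N_x|\D$. Its load is the load $\ell(u)$ of the path system on $Z^*$.

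\begin{cla}\label{c0}
$k(Z_0)\le An_0$.
\end{cla}

\begin{proof}
Let $Z=\{x\in Z_0:k(x)\ge k_0\}$. Take $N_x=N(x)$ and all paths $uvx$, and use the tests $(p_1,\Lambda,\rho_0)$ and $(p_2,\Lambda,\rho_0)$. By Claim~\ref{core}, it suffices to show that there is no core. Suppose that $Z^*$ is one.

By Lemma~\ref{VAL}, a neighbor of $x\in Z^*$ has fewer than $d(x)$ neighbors in $Z^*$. It follows that the path system is $1$-even. Choose $z\in Z^*$ of minimum degree, so that $d(z)=\tau$. By the second test, $z$ has a neighbor $y$ as in Lemma~\ref{final}, with $\lambda=\Lambda$.

By the first test, all but $\D/32$ neighbors $v$ of $z$ have $D(v)\ge(\Lambda-1)\D$. In any coloring of $G-zy$, all but $\D/100$ of these are robust, by Lemma~\ref{robust}. So there is always a removable set $F$ with $d(z)-1-|F|\le\min\{\D/4,\tau\}$. This contradicts Lemma~\ref{final}.
\end{proof}

For $Z_1$ and $Z_2$ we obtain reparable neighbors from Lemma~\ref{boost}. Let $Z^*\subseteq Z_1\cup Z_2$ be a core for a list of tests that includes
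\begin{equation}\label{tests}
(p_1,\lambda_1,\rho_1)\quad\text{and}\quad(p_1,\lambda_2,\rho_2).
\end{equation}
Let $z\in Z^*$ and $y\in N(z)$, and let $\phiv$ be a uniformly random coloring of $G-zy$. Put $r=2L$. We partition the colors into sets $C_1,\dots,C_r$. After seeing $\phiv$, we place at most $2r$ colors as we wish, and we place all others independently and uniformly at random.

For each vertex $u$, fix a maximal set $X_u\subseteq(N(u)\cap Z^*)\setminus\{z,y\}$ with $k(X_u)\le\D$. If $\ell_1(u)\ge\lambda_i$ with $i\le2$, then $k(X_u)\ge\lambda_i\D/2$. An {\it item} of $u$ is a pair $(x,t)$ with $x\in X_u$ and $t\in\phibar(x)$. It {\it involves} the colors $\phiv(ux)$ and $t$, and it has {\it type} $(i,j)$ if $\phiv(ux)\in C_i$ and $t\in C_j$. We make three definitions.
\begin{itemize}
\item A vertex $u$ is {\it typical} if $\ell_1(u)\ge\lambda_2$, each color is involved in at most $2\gamma\D$ of its items, and it has at least $k(X_u)/(2r^2)$ items of each type.
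\item A vertex of $Z^*\setminus\{z,y\}$ is {\it active} if all but at most $2\rho_2\D$ of its neighbors are typical.
\item A vertex $u$ is {\it good} if $\ell_1(u)\ge\lambda_1$ and it has at least $k(X_u)/(4r^2)$ items $(x,t)$ of each type with $x$ active.
\end{itemize}

\begin{cla}\label{good}
A vertex $u$ with $\ell_1(u)\ge\lambda_1$ is good with probability at least $1-\rho_1/10$.
\end{cla}

\begin{proof}
First let $\ell_1(u)\ge\lambda_2$, and let $x,x'\in X_u$ be distinct. Consider the pairs $(c,t)$ with $c\in\phibar(x)\cap\phibar(x')$ and $t\notin\phibar(x)$. Let $b(x,x')$ count those for which $P_x(c,t)$ ends at $x'$. For each of the others, switching $P_x(c,t)$ gives a coloring in which $x$ misses $t$ and $x'$ misses $c$, and this map is injective for fixed $(c,t)$. Hence
$$d(x)\,\mathbb E|\phibar(x)\cap\phibar(x')|\le k(x)k(x')+\mathbb E\,b(x,x').$$
We have $d(x)\ge\D/2$ and $\sum_xb(x,x')\le k(x')\D$. Let $m_c$ be the number of vertices of $X_u$ missing $c$. Summing over $x$ and $x'$ gives $\mathbb E\sum_cm_c^2\le5\D$.

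So with probability at least $1-5/(\gamma^2\D)$, all $m_c$ are at most $\gamma\D$, and then each color is involved in at most $2\gamma\D$ items. Given such a coloring, the number of items of a given type has mean at least $(k(X_u)-4r\gamma\D)/r^2$ and variance at most $4\gamma\D^2$. By Chebyshev's inequality, $u$ is typical with probability at least $1-\sqrt\gamma$.

By the second test in \eqref{tests} and Markov's inequality, each vertex of $Z^*\setminus\{z,y\}$ fails to be active with probability at most $\sqrt\gamma/\rho_2$. A typical vertex $u$ with $\ell_1(u)\ge\lambda_1$ is good unless the inactive vertices of $X_u$ have total deficiency greater than $k(X_u)/(4r^2)$. So the failure probability is at most $\sqrt\gamma+4r^2\sqrt\gamma/\rho_2\le\rho_1/10$.
\end{proof}

Put $\alpha=\rho_1\lambda_1/(8r^2)$ and $\alpha'=\lambda_2/(8r^2)$. Let $C$ be some $C_j$ with at most one color deleted. In the graph $(G-zy)_C$, with $Z=Z^*\setminus\{z,y\}$, every typical vertex is rich in the sense of Lemma~\ref{boost}. That lemma gives the following.
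\begin{itemize}
\item[$(*)$] If a set $T$ of active vertices misses at least $\alpha\D$ colors of $C$ in total, then after some $C$-recoloring, $140$ vertices of $T$ miss a common color of $C$.
\end{itemize}

\begin{cla}\label{many}
With probability at least $0.9$, the following holds for every $C_j$ that contains two colors missing at $z$: all but at most $3\rho_1\D$ neighbors of $z$ are reparable within $C_j$.
\end{cla}

\begin{proof}
By the first test in \eqref{tests} and Claim~\ref{good}, with probability at least $0.9$ all but $2\rho_1\D$ neighbors of $z$ are good. Suppose that at least $\rho_1\D$ good neighbors $v$ are not reparable within $C_j$. Together they have at least $\alpha\D^2$ items $(x,t)$ of type $(j,j)$ with $x$ active. For at least $\alpha\D$ of these items, the edge $vx$ has the same color $c$. Apply $(*)$ to their vertices $x$, with $C=C_j\setminus\{c\}$.

The vertex $z$ still misses two colors $a,a'\in C_j$. Apply Lemma~\ref{three} in $(G-zy)_{C_j}$, with $\Pi$ saying that $z$ misses $a$ and $a'$, and with all $\Pi_i$ empty. One of the edges $vx$ receives color $a$, and its end $x$ misses $a'$. By Lemma~\ref{repair}(b), this $v$ is reparable within $C_j$, a contradiction.
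\end{proof}

\begin{cla}\label{c1}
$k(Z_1)\le\eta n/3$.
\end{cla}

\begin{proof}
Otherwise $Z_1$ has a core $Z^*$ for the tests \eqref{tests} and $(p_1,\lambda_0,\rho_0)$. Choose $z\in Z^*$ and $y\in N(z)$ with $\ell_1(y)\ge\lambda_0$. Place two colors missing at $z$ in $C_1$, and one color missing at $y$ in $C_2$. Fix an outcome in which $y$ is good and the conclusion of Claim~\ref{many} holds.

The vertex $y$ has at least $\lambda_0\D/(8r^2)$ items $(x,t)$ of type $(3,2)$ with $x$ active. Discard those for which $\phiv(yx)=\phiv(zv)$ for some $v$ that is not reparable within $C_1$. This removes at most $3\rho_1k_0\D$ items, so at least $\alpha\D$ remain. By $(*)$, after a $C_2$-recoloring two of the remaining vertices $x$ miss a common color $t\in C_2$.

The vertex $y$ misses some $\beta\in C_2$. At one of the two vertices $x$ we can trade $t$ for $\beta$ without affecting $y$. Let $c\in C_3$ be the color of $yx$, and recolor $yx$ with $\beta$. If $z$ misses $c$, color $zy$ with $c$. Otherwise uncolor the edge $zv$ of color $c$, color $zy$ with $c$, and repair $zv$ within $C_1$. Either way $G$ is colored with $\D$ colors, a contradiction.
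\end{proof}

It remains to treat $Z_2$ and $Z_3$. For $x\in Z_2$, let $N_x=N(x)$. Let $h(v)$ be the number of neighbors of $v$ with deficiency greater than $\gamma\D$. For $x\in Z_3$, let
$$N_x=\begin{cases}N(x)&\text{if $h(v)\le\theta d(x)$ for all $v\in N(x)$},\\ \{v\in N(x):h(v)\le\theta^2d(x)\}&\text{otherwise.}\end{cases}$$

\begin{cla}\label{Nx}
Let $z\in Z_3$. For every $y\in N(z)$ and every coloring of $G-zy$, all but at most $2K/(\gamma\theta^2)$ vertices of $N(z)\setminus N_z$ are robust. Moreover, $|N_z|\ge\theta d(z)/2$, and $h(v)\le2\theta|N_z|$ for all $v\in N_z$.
\end{cla}

\begin{proof}
Since $d(z)\ge1/\eps$, every $v\in N(z)\setminus N_z$ has $D(v)\ge\gamma\theta^2d(z)\D/2\ge K\D$. So the first assertion follows from Lemma~\ref{robust}. The others are clear in the first case of the definition of $N_z$.

In the second case, choose $y\in N(z)$ with $h(y)>\theta d(z)$, a coloring $\phiv$ of $G-zy$, and $\beta\in\phibar(y)$. For each $t$, the chain $P_y(\beta,t)$ has at most one end other than $y$. So all but at most $1/\gamma$ of the neighbors $x\ne z$ of $y$ with $k(x)>\gamma\D$ can trade some missing color $t$ for $\beta$ without affecting $y$. For such an $x$, make this trade and recolor $yx$ with $\beta$. Now $y$ misses $c=\phiv(yx)$, so some edge $zv$ has color $c$. Uncolor $zv$ and color $zy$ with $c$.

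Only the classes of $\beta,t,c$ have changed, and $G$ has no coloring. Hence $v$ is not robust. Different vertices $x$ give different vertices $v$, and so
$$|N_z|\ge\theta d(z)-1-\frac1\gamma-\frac{2K}{\gamma\theta^2}\ge\frac{\theta d(z)}2.$$
The last assertion follows from this.
\end{proof}

For $x\in Z_2\cup Z_3$, we use the paths $uvx$ with $v\in N_x$ and $|N(u)\cap N_x|\le\theta|N_x|$. The resulting path system is $2\gamma$-even on any nonempty subset of $Z_2$. By Claim~\ref{Nx}, it is $2\theta$-even on any nonempty subset of $Z_3$.

At most $\D/\theta$ vertices $u$ have $|N(u)\cap N_x|>\theta|N_x|$, and $x$ is one of them. No vertex of $N_x$ is exceptional, and $|N_x|\ge\theta/(2\eps)$. So Lemma~\ref{sparse} gives the following.
\begin{itemize}
\item[$(**)$] If $z$ passes a test $(p_2,\lambda,\rho)$, then at most $(\rho+\xi)|N_z|\D$ pairs $(v,u)$ with $v\in N_z$ and $u\in N(v)$ satisfy $u=z$ or $\ell(u)<\lambda$.
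\end{itemize}
In particular, if $z$ passes $(p_2,\lambda_0,\rho_0)$, then it has a neighbor $y$ as in Lemma~\ref{final}, with $\lambda=\lambda_0$.

\begin{cla}\label{c2}
$k(Z_2)\le\eta n/3$.
\end{cla}

\begin{proof}
Otherwise $Z_2$ has a core $Z^*$ for the tests \eqref{tests} and $(p_2,\lambda_0,\rho_0)$. Choose $z\in Z^*$ and a neighbor $y$ as above. Place two colors missing at $z$ in each $C_j$. Let $F$ be the set of vertices of $N(z)\setminus\{y\}$ that are reparable within every $C_j$.

Any set of at most $L$ colors avoids at least $L$ of the sets $C_j$, so $F$ is removable. Note that $\tau\ge\D/2$. By Claim~\ref{many}, with probability at least $0.9$ we have
$$d(z)-1-|F|\le3r\rho_1\D\le\frac{\lambda_0\tau}{4K}\le\frac\D4.$$
This contradicts Lemma~\ref{final}.
\end{proof}

\begin{cla}\label{c3}
$k(Z_3)\le\eta n/3$.
\end{cla}

\begin{proof}
Otherwise $Z_3$ has a core $Z^*$ for the tests $(p_2,\lambda_0,\rho_0)$ and $(p_2,\lambda_3,\rho_3)$. Choose $z\in Z^*$ with $|N_z|=\tau$, and a neighbor $y$ as above. Let $\phiv$ be a uniformly random coloring of $H=G-zy$, and apply Lemma~\ref{recept} with $\lambda=\lambda_3$.

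We count the pairs $(v,u)$ with $v\in N_z$ and $u\in N(v)$ such that $u=z$ or $u$ is not receptive. By $(**)$, at most $(\rho_3+\xi)\tau\D$ of them have $u=z$ or $\ell(u)<\lambda_3$. Since $k_*>\gamma\D$, each vertex lies in $W$ with probability at most $\rho_3/2$. So with probability at least $\frac12$, at most $\rho_3\tau\D$ pairs have $u\in W$. In all other pairs, $u$ lies in a set of size at most
$$\frac{Kd(z)\D}{\lambda_3\tau}\le\frac{2K\D}{\lambda_3\theta}\le\frac\D\xi,$$
so there are at most $\xi\tau\D$ of them by Lemma~\ref{sparse}. Thus, with probability at least $\frac12$, there are at most $3\rho_3\tau\D$ pairs in all. In that case all but $6\rho_3\tau/\gamma$ vertices $v\in N_z$ are in at most $\gamma\D/2$ pairs.

Every such $v$ is robust. Indeed, let $B$ be a set of fewer than $R$ colors. As $z$ misses more than $\gamma\D$ colors, some $p\in\phibar(z)\setminus B$ is either missing at $v$ or appears on an edge from $v$ to a receptive vertex. Then Lemma~\ref{repair}(a) or (c) applies.

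By Claim~\ref{Nx}, the set $F$ of robust vertices other than $y$ therefore satisfies
$$d(z)-1-|F|\le\frac{6\rho_3\tau}{\gamma}+\frac{2K}{\gamma\theta^2}\le\frac{\lambda_0\tau}{4K}\le\frac\D4$$
with probability at least $\frac12$. This contradicts Lemma~\ref{final}.
\end{proof}

Claims \ref{c0}, \ref{c1}, \ref{c2} and \ref{c3} give $n(\D-\avd(G))=k(V(G))\le An_0+\eta n$, which proves Theorem~\ref{main}. \qed

\end{document}
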